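\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\sgn}{sgn}

\title{Every Symmetric Set of Faces is a Set of Fibered Faces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a centrally symmetric rational polytope $B$ and a symmetric set of its top-dimensional faces, we build a closed $3$-manifold whose Thurston norm ball is a rescaled copy of $B$ and whose fibered faces are exactly the given ones. The manifold is hyperbolic whenever the set is nonempty.
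\end{abstract}

\maketitle

\section{Introduction}

The fibrations of a closed oriented $3$-manifold $M$ over the circle are organized by its Thurston norm $x_M$. The unit ball of $x_M$ is a symmetric rational polyhedron in $H^1(M;\R)$, and the fibered classes are the integer points in the open cones over some of its top-dimensional faces \cite{Thu86}. Thus $M$ determines a polyhedron with certain faces marked, and one can ask which marked polyhedra occur.

Thurston treated polygons, with any prescribed symmetric collection of fibered edges \cite[Section~4]{Thu86}; see also \cite{PSV} for polygons coming from tunnel number-one manifolds. Much less is known in higher dimensions. Sane realized a family of polytopes in even dimensions by manifolds with no fibered faces \cite{Sane}. The closest result to ours is due to Cigna, who realized every sum of absolute values of rational linear functionals by a graph manifold, with respect to a rational basis and modulo the classes of norm zero \cite{Cigna}. He also showed that graph manifolds give no other norms, and that either all of their faces fiber or none do. See \cite{Kitayama} for a survey. We show that, up to scale, every marked polytope occurs.

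\begin{maintheorem}
Let $n\geq 2$, let $x$ be a norm on $\R^n$ whose unit ball is a polytope with rational vertices, and let $\mathcal M$ be a set of top-dimensional faces of this ball with $\mathcal M=-\mathcal M$. There are a closed connected oriented $3$-manifold $M$, an isomorphism $H^1(M;\Z)\cong\Z^n$, and an integer $k>0$ such that $x_M=kx$ and the fibered faces of $M$ correspond exactly to the members of $\mathcal M$. If $\mathcal M$ is nonempty, then $M$ can be taken to be hyperbolic.
\end{maintheorem}

For example, in every dimension there is a closed hyperbolic $3$-manifold whose norm ball is a cube all of whose faces fiber. Bieri--Neumann--Strebel proved that their invariant of $\pi_1(M)$ is the radial projection of the open fibered faces \cite{BNS}. Together with Thurston's work, this gives one direction of the following characterization. The Main Theorem gives the other.

\begin{corollary}
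Let $n\geq2$. A nonempty subset of $S^{n-1}$ is the Bieri--Neumann--Strebel invariant of the fundamental group of a closed oriented hyperbolic $3$-manifold if and only if it is the radial projection of a symmetric union of open top-dimensional faces of a symmetric rational $n$-dimensional polytope.
\end{corollary}

Our method resembles the realization of weak Perron numbers as end-periodic stretch factors by Hillen--Loving--Wu \cite{HLW}, which in turn follows Baik--Rafiqi--Wu \cite{BRW}. They place a rectangle at each vertex of a directed graph and cut it in two ways, once by the incoming edges and once by the outgoing edges. An eigenvector equation makes the pieces match, the sides of the pieces are identified along their left and right orbits, and what fails to fit is absorbed by adding topology. We use no theorem from \cite{HLW}, but our construction is analogous, with surfaces in place of rectangles and Euler characteristic in place of length. It produces a fibration from one orientation of a weighted graph.

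The new difficulty is that a single manifold must come from many orientations of the same graph, one for each pair of faces. So the piece at a vertex has to be a product in many different ways at once, and constructing such pieces (Proposition~\ref{prop:filling}) is the heart of the paper. The use of many edge orientations of one complex goes back to Jankiewicz--Norin--Wise \cite{JNW}, building on Bestvina--Brady \cite{BB}. The surfaces we use to compute the norm are carried by branched surfaces in the manner of Oertel \cite{Oertel}.

\subsection*{Structure of the Paper}
Section~\ref{sec:background} collects the facts that we need about fibrations. In Section~\ref{sec:warmup}, we glue a $3$-manifold from a weighted $2$-complex and study a single orientation.

In Section~\ref{sec:complex}, we build a weighted $2$-complex from the norm $x$, with one orientation for each pair of faces. Section~\ref{sec:networks} breaks a vertex of this complex into an acyclic network of four-valent junctions. In Section~\ref{sec:filling}, we turn such networks into the $3$-dimensional pieces placed at the vertices.

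In Section~\ref{sec:homology}, we remove the unwanted homology and identify the fibered faces. We make the manifold hyperbolic in Section~\ref{sec:hyperbolic}, and we close with some questions in Section~\ref{sec:discussion}.

\section{Background}\label{sec:background}

\subsection{The Thurston norm}
Let $M$ be a closed connected oriented $3$-manifold. For $\phi\in H^1(M;\Z)$, the number $x_M(\phi)$ is the least value of $\sum\max(0,-\chi(S_j))$ over embedded surfaces dual to $\phi$ with components $S_j$. It extends to a seminorm on $H^1(M;\R)$. The class $\phi$ is \emph{fibered} if it is induced by a fibration over $S^1$, and then the fiber realizes $x_M(\phi)$ \cite{Thu86}. A closed mapping torus is hyperbolic exactly when its monodromy is pseudo-Anosov \cite{Otal}.

\begin{theorem}[{McMullen \cite[Proposition~6.1]{McM}}]\label{thm:mcm}
If $\phi$ is primitive and the associated infinite cyclic cover $M_\phi$ has finite first Betti number, then $b_1(M_\phi)\leq x_M(\phi)+2$.
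\end{theorem}

\subsection{Products and Dehn twists}
Let $X$ be a compact connected oriented $3$-manifold whose boundary is the union of two connected surfaces $R^+$ and $R^-$ along their common nonempty boundary. We say that $X$ is a \emph{product over $R^+$} if $(X,R^+)\cong(R^+\times[0,1],R^+\times\{1\})$. In that case it is also a product over $R^-$. The following is \cite[Theorem~10.2]{Hempel} combined with the Poincar\'e conjecture.

\begin{theorem}[Stallings]\label{thm:stallings}
If $\chi(R^+)<0$ and $\pi_1(R^+)\to\pi_1(X)$ is an isomorphism, then $X$ is a product over $R^+$.
\end{theorem}

We write $T_\gamma$ for the Dehn twist about $\gamma$, and say that two curves \emph{cross} if their geometric intersection number is positive. The next lemma is due to Long--Morton \cite{LM} and Fathi \cite{Fathi}. We recall the argument because we need it for surfaces with boundary.

\begin{lemma}\label{lem:LM}
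Let $g$ be an orientation-preserving homeomorphism of a compact connected oriented surface $Z$ with $\chi(Z)<0$. Let $\gamma$ be an essential non-peripheral curve such that every essential non-peripheral curve crosses some $g^l(\gamma)$. Then $T_\gamma^jg$ is pseudo-Anosov for all large $j$.
\end{lemma}

\begin{proof}
The complement $V$ of $\gamma$ in the mapping torus of $g$ is irreducible. Isotope an incompressible torus in $V$ to meet $Z-\gamma$ minimally. It is cut into annuli in $Z\times[0,1]$, each of which is vertical or turns around a copy of $\gamma$. If all are vertical, the torus meets $Z$ in an invariant system of curves missing the orbit of $\gamma$, so it is peripheral. A string of $l>0$ vertical annuli between two turning annuli would show that $g^l(\gamma)=\gamma$ and that no intermediate image crosses $\gamma$, contrary to hypothesis. If all the annuli turn, the torus surrounds $\gamma$. Hence $V$ is atoroidal.

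A normal cyclic subgroup of $\pi_1(V)$ acts trivially on the tree dual to $Z-\gamma$, so it lies in $\pi_1(Z)$ and is trivial. Thus $V$ is not Seifert fibered, and so it is hyperbolic. The mapping tori of $T_\gamma^jg$ are fillings of $V$ along distinct slopes, and the hyperbolic Dehn surgery theorem finishes the proof.
\end{proof}

\section{Warm Up: One Fibration}\label{sec:warmup}

We first describe the gluing and explain what a single orientation gives. The notation of this section is kept for the rest of the paper.

Let $K$ be a finite connected $2$-complex whose $2$-cells are attached along closed edge paths without backtracking. Edges are oriented, and $\bar e$ is the reverse of $e$. If $e$ is followed by $e'$ on the boundary of a $2$-cell, we say that $\bar e$ and $e'$ form a \emph{corner}. Assume that the vertex links are connected and that the $2$-cells pass over each edge $e$, in either direction, a positive even number of times. Fix positive integer weights $w_e=w_{\bar e}$ and a large integer $N$.

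The \emph{page} $P_e$ is the compact connected oriented surface with $\chi(P_e)=-2Nw_e$ and with one boundary circle for each passage over $e$. We take $N$ large enough that every page has genus at least $2$. Let $P_{\bar e}$ be $P_e$ with the opposite orientation. Identify each boundary circle of $P_e$ with $S^1$, preserving orientation exactly when the passage is in the direction of $e$.

For a vertex $c$, take a copy of $P_e$ for each edge $e$ starting at $c$, and glue the two circles belonging to each corner at $c$. The result is a closed connected oriented surface $F_c$. We call the copies of the pages its \emph{patches} and the glued circles its \emph{seams}.

Suppose that each $F_c$ bounds a compact connected oriented $3$-manifold $X_c$. Glue the patch $P_e$ to the patch $P_{\bar e}$ for every $e$. The seams belonging to one $2$-cell become a single circle, called a \emph{binding}, around which the pieces fit together cyclically. We obtain a closed connected oriented $3$-manifold $M$.

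Let $Y\subset M$ be the union of the pages. Its $2$-cycles are the sums $Y_u=\sum u(e)P_e$, with one term for each pair $\{e,\bar e\}$, where $u$ is a $1$-cocycle on $K$. The cycles $\partial X_c$ correspond to generators of the coboundaries. So $u\mapsto Y_u$ induces a homomorphism
\[
\sigma:H^1(K;\Z)\to H_2(M;\Z)\cong H^1(M;\Z).
\]

An \emph{orientation} $O$ of $K$ is a choice of one edge from each pair $\{e,\bar e\}$. It is \emph{monotone} if the boundary of every $2$-cell consists of two nontrivial directed paths with the same start and the same end. We call these the \emph{left} and \emph{right} paths. Let $R_c^+\subset F_c$ be the union of the patches $P_e$ with $e\in O$, and let $R_c^-$ be the union of the others.

\begin{proposition}\label{prop:one}
Let $O$ be monotone, let $u$ be an integer cocycle that is positive on $O$, and put $\phi=\sigma[u]$.
\begin{enumerate}
\item[(i)] If every $X_c$ is a product over $R_c^+$, then $\phi$ is fibered.
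\item[(ii)] If every $H_*(X_c,R_c^+;\Z)$ is $\Z/2$ in degree $1$ and zero otherwise, then $\phi$ is not fibered.
\end{enumerate}
In both cases $x_M(\phi)=2N\sum_{e\in O}w_eu(e)$.
\end{proposition}

\begin{proof}
Take $u(e)$ parallel copies of $P_e$ for each $e\in O$. At a binding, the left and right paths carry the same number of sheets because $u$ is a cocycle. Join the $j$th sheet on the left to the $j$th sheet on the right by an annulus. This gives a closed oriented surface $S_u$ dual to $\phi$, with $-\chi(S_u)=2N\sum_{e\in O} w_eu(e)$.

The manifold $M$ cut along $S_u$ consists of the pieces $X_c$ and of product regions between consecutive sheets. These are glued along vertical annuli, which in $X_c$ are neighborhoods of the curves $\partial R_c^+$. In case (i) the cut manifold is therefore an interval bundle, and $S_u$ is a fiber.

In case (ii), duality shows that $H_*(X_c,R_c^-;\Z)$ is also $\Z/2$ in degree $1$ and zero otherwise. So the homology of the cut manifold relative to either copy of $S_u$ is finite, nonzero, and concentrated in degree $1$. Let $M_\phi$ be the possibly disconnected cover made by stacking copies of the cut manifold. The exact sequences of triples show that $H_*(M_\phi,S_u;\Z)$ is an infinite torsion group concentrated in degree $1$. Hence $H_1(M_\phi;\Z)$ is not finitely generated, and $\phi$ is not fibered.

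We also get $H_*(M_\phi;\Q)\cong H_*(S_u;\Q)$. If $S_u$ has $d$ components, then $\phi$ is $d$ times a primitive class, and each component of $M_\phi$ has first Betti number $2-\chi(S_u)/d$. Theorem~\ref{thm:mcm} gives $x_M(\phi)\geq-\chi(S_u)$. Equality holds because $S_u$ has no spherical components.
\end{proof}

\begin{remark}\label{rem:monodromy}
In case (i), the monodromy shifts each copy of a page to the next one. The last copies of the pages entering $c$ form $R_c^-$, and the product structure of $X_c$ carries this surface to $R_c^+$, which is formed by the first copies of the pages leaving $c$. This is the analogue of the piece map of \cite{HLW}. For one orientation, product fillings are easy to find. It is enough that $R_c^\pm$ be connected and that the weights entering and leaving $c$ have equal sums, since then $R_c^+$ and $R_c^-$ are homeomorphic relative to their boundary.
\end{remark}

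\section{A Weighted 2-Complex}\label{sec:complex}

From now on, fix $x$ and $\mathcal M$ as in the Main Theorem. Let $\pm v_1,\dots,\pm v_m\in\Q^n$ be the vertices of the dual ball, so that $x(\phi)=\max_i|\phi(v_i)|$. The cones over the top-dimensional faces are $\pm C_i$, where $C_i=\{\phi: x(\phi)=\phi(v_i)\}$. Let $I$ be the set of $i$ for which the face of $C_i$ lies in $\mathcal M$.

\begin{definition}
A \emph{type} is a vector $s\in\{\pm1\}^m$, and $\one=(1,\dots,1)$. A \emph{half-cube} is the set of all types with a given value in one given coordinate. A \emph{system} is a finite multiset of types. It is \emph{balanced} if its members sum to zero in $\Z^m$. It is \emph{full} if it is balanced and contains every type in some half-cube.
\end{definition}

Giving every edge a type $s(e)$, with $s(\bar e)=-s(e)$, amounts to giving $m$ orientations $O_i=\{e:s_i(e)=1\}$. This section proves the following.

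\begin{proposition}\label{prop:complex}
There is a complex $K$ as in Section~\ref{sec:warmup}, with types and positive integer weights on its edges, such that the following hold.
\begin{enumerate}
\item[(K1)] Every $O_i$ is monotone, and the $2$-cells come in groups of four with the same attaching map.
\item[(K2)] At each vertex $c$, the system with $w_e$ copies of $s(e)$ for each edge $e$ starting at $c$ is full.
\item[(K3)] At each vertex there start two edges of opposite types, each of which forms a corner with every other edge starting there.
\item[(K4)] There are a surjection $\Phi:H_1(K;\Z)\to\Z^n$ with finite kernel and an integer $\kappa>0$ such that $\Phi\big(\sum_{e\in O_i}w_ee\big)=\kappa v_i$ for all $i$.
\item[(K5)] For every rational $\phi$ in the interior of $C_i$, the class $\phi\circ\Phi$ is represented by a rational cocycle that is positive on $O_i$.
\end{enumerate}
\end{proposition}

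\subsection{Steps}
Choose a finite set $\Psi=-\Psi$ of nonzero integer vectors, consisting of one vector on each extreme ray of the cones $\pm C_i$ and of vectors $\pm\phi_i$ with $\phi_i$ interior to $C_i$. Let $E$ be the space of odd functions $\Psi\to\R$. It has one coordinate for each pair $\pm\psi$. We regard $\R^n$ as a subspace of $E$ by letting $z$ be the function $\psi\mapsto\psi(z)$.

For a type $s$, put
\[
\Delta_s=\{a\in E:\ s_ia(\phi_i)>0\text{ and }s_ia(\psi)\geq0\text{ for all }i\text{ and all }\psi\in\Psi\cap C_i\}.
\]
These conditions force each coordinate either to vanish or to have a given sign. So the closure of $\Delta_s$ is an orthant in a coordinate subspace $U_s$. Note that $\Delta_{-s}=-\Delta_s$. Define
\[
\lambda_s(\psi)=\prod_{i=1}^m\frac12\Big(1+\frac{s_i\psi(v_i)}{x(\psi)}\Big),
\qquad
t_s(\psi)=x(\psi)\big(\lambda_s(\psi)-\lambda_s(-\psi)\big).
\]
The number $\lambda_s(\psi)$ is nonnegative, and it is positive exactly when $\Delta_s$ allows $a(\psi)>0$. Thus $t_s$ is a rational point in the relative interior of $\Delta_s$. For fixed $\psi$, the $\lambda_s(\psi)$ form a probability distribution in which $s_i$ has mean $\psi(v_i)/x(\psi)$. It follows that the $U_s$ span $E$ and, with $\mathcal S=\{s:s_1=1\}$, that
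\begin{equation}\label{eq:mean}
\sum_{s\in\mathcal S}s_it_s=v_i\qquad\text{for all }i.
\end{equation}

\begin{lemma}\label{lem:steps}
There is a finite list $A$ of integer vectors $a\in\Delta_{s(a)}$, with $s(a)\in\mathcal S$, such that the following hold.
\begin{enumerate}
\item Every type in $\mathcal S$ occurs, every vector in the list occurs at least twice, and $A$ generates the integer lattice of $E$.
\item There is $q>0$ with $\sum_{a\in A}s_i(a)\,a=qv_i$ for all $i$.
\item The linear relations among the members of $A$ are spanned by relations among members of a single type and by relations $\pm a\pm a'\pm a''=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel of the sum map $\bigoplus_{s\in\mathcal S}U_s\to E$ is spanned by the elements $(\epsilon,-\epsilon)\in U_s\oplus U_{s'}$, where $\epsilon$ is a coordinate vector lying in both subspaces. Consider each such triple $s,s',\epsilon$, allowing $s=s'$. After changing the signs of $s$ and $s'$, we may assume that adding $\epsilon$ preserves $\Delta_s$ and $\Delta_{s'}$. Choose integer vectors $a\in\Delta_s$ and $a'\in\Delta_{s'}$ that are supported on $\{\pm\phi_i\}$ and differ at every $\phi_i$. Then $a''=a-a'$ also lies in some $\Delta_{s''}$. The two relations
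\[
a-a'-a''=0,\qquad (a+\epsilon)-(a'+\epsilon)-a''=0
\]
differ by $(\epsilon,-\epsilon)$.

List all the vectors in these relations, with signs chosen so that their types lie in $\mathcal S$. For each $s\in\mathcal S$, add one more vector, chosen so that the vectors of type $s$ sum to $q't_s$. If $q'$ is large and sufficiently divisible, this vector is an integer point of $\Delta_s$. Finally, repeat the whole list. Now (1) is clear and (2) follows from \eqref{eq:mean}. The map $\R^A\to\bigoplus U_s$ is onto, and its kernel is spanned by relations of a single type. This gives (3).
\end{proof}

\subsection{A weighted graph}
Let $\rho:\R^A\to E$ send the basis vector $\mathbf e_a$ to $a$, and let $\bar\rho$ be the induced map to $E/\R^n$. Give $E/\R^n$ a Euclidean norm. For large $r$, put
\[
\Omega=\{y\in\R^A:\|\bar\rho(y)\|<r\},\qquad \Gamma=\Z^A\cap\rho^{-1}(\Z^n).
\]
The open convex set $\Omega$ is invariant under $\Gamma$, and $\Omega/\Gamma$ is relatively compact. By Lemma~\ref{lem:steps}(2), $\Omega$ is also invariant under translation along each of the vectors $\xi_i=(s_i(a))_{a\in A}$.

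Tile $\R^A$ by unit cubes. Take a vertex for each cube that meets $\Omega$ and an edge for each facet that meets $\Omega$, and let $G_0$ be the quotient of this graph by $\Gamma$. It is finite and connected. An edge in the direction $\pm\mathbf e_a$ has type $\pm s(a)$ and \emph{displacement} $\pm a$. Its weight $w_e>0$ is the volume of the part of its facet that lies in $\Omega$. (This way of producing weights is familiar from box splines \cite{box}.) Total displacement defines a homomorphism $\Phi:H_1(G_0;\Z)\to\Z^n$, which is onto by Lemma~\ref{lem:steps}(1).

Call a closed edge path \emph{admissible} if it does not backtrack, its total displacement is zero, and for every $i$ the sign $s_i$ changes exactly twice around it.

\begin{lemma}\label{lem:graph}
For large $r$, the graph $G_0$ has the following properties.
\begin{enumerate}
\item At each vertex, the edges $e$ starting there satisfy $\sum w_es(e)=0$, and their types span $\R^m$.
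\item There is $\kappa>0$ with $\Phi\big(\sum_{e\in O_i}w_ee\big)=\kappa v_i$ for all $i$.
\item Admissible paths span $\ker\Phi$ over $\Q$.
\item Given a vertex $c$, an index $l$ and a sign $\eta$, there is an edge $d$ starting at $c$ with $s_l(d)=\eta$ such that every other edge starting at $c$ forms a corner with $d$ in some admissible path.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply the divergence theorem to the constant field $\xi_i$ on the intersection of a cube with $\Omega$. There is no flux through $\partial\Omega$, so $\sum w_es_i(e)=0$. The $\xi_i$ are linearly independent because every type in $\mathcal S$ occurs. A line through an interior point of the intersection, in a nonzero direction $\sum c_i\xi_i$, stays in $\Omega$ and leaves the cube transversely through some facet. The corresponding edge has $\sum c_is_i(e)\neq0$. Hence the types span.

(2) The flow along $\xi_1$ increases the coordinate $y_a$ at unit speed. In unit time, the facets orthogonal to $\mathbf e_a$ therefore sweep out $\Omega/\Gamma$ exactly once. So their total weight is $\operatorname{vol}(\Omega/\Gamma)$ for every $a$, and we can apply Lemma~\ref{lem:steps}(2).

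(3) A codimension-two face of the tiling that meets $\Omega$ gives a closed path with types $s,s',-s,-s'$. We call it a \emph{square}; it is admissible. Since $\Omega$ is convex, general position shows that $H_1(G_0;\Z)$ modulo the squares is $\Gamma$. It remains to treat $\ker\rho\cap\Z^A$, which is rationally spanned by finitely many relations as in Lemma~\ref{lem:steps}(3). Each of them gives a closed path in $G_0$, starting at a cube containing the origin, once $r$ is large. For a relation of a single type we traverse the positive terms first. The path is then admissible, since the values of its displacements at $\phi_i$ sum to zero and so take both signs. The same reason shows that a relation with three terms gives an admissible path.

(4) Call a direction $\mathbf d=\pm\mathbf e_a$ \emph{inward} if $y+t\mathbf d\in\Omega$ for all $t\in[0,1]$ and all $y\in\Omega$ in the cube of $c$. We claim that one of the directions $\mathbf d=\eta s_l(a)\mathbf e_a$ is inward. Their images under $\bar\rho$ span $E/\R^n$ and sum to zero. By compactness there is $\varepsilon>0$ such that every unit vector has inner product at most $-\varepsilon$ with one of these images.

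In what follows, $O(1)$ is independent of $r$. Either every direction is inward, or $\|\bar\rho\|\geq r-O(1)$ on the cube. In the second case, one of our directions satisfies $\langle\bar\rho(y),\bar\rho(\mathbf d)\rangle\leq-\varepsilon r+O(1)$ on the whole cube. For large $r$ this gives $\|\bar\rho(y+t\mathbf d)\|\leq\|\bar\rho(y)\|$ for $t\in[0,1]$, which proves the claim.

Moving a point of $\Omega$ in the direction $\mathbf d$ shows that there is an edge $d$ in this direction. Starting from a point on another facet shows that $d$ forms a corner of a square with every edge at $c$ not parallel to it. Finally, suppose that $e$ starts at $c$ in the direction $-\mathbf d$. A second occurrence of $a$ in the list gives another inward edge $d'$. The squares on $d,d'$ and on $e,d'$ form a rectangle, whose boundary is admissible and has the corner $d,e$.
\end{proof}

\subsection{Splitting the vertices}
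The vertices of $G_0$ need not satisfy (K2) or (K3). We correct this by replacing each of them with a cluster.

There is a finite set $\Pi\subset\R^m$ whose points differ pairwise in every coordinate, such that for each $p\in\Pi$ the types $\sgn(p'-p)$ include a half-cube. Indeed, take the integer points with $\|p\|_1\leq m^2$. If $|p_l|\geq m$, we can move $p_l$ by $m$ toward zero and move every other coordinate by $\pm1$ without leaving the set. If there is no such $l$, we can move all coordinates by $\pm1$. A small generic perturbation of this set is the required $\Pi$.

\begin{proof}[Proof of Proposition~\ref{prop:complex}]
Let $G$ have vertices $(c,p)$, with $c$ a vertex of $G_0$ and $p\in\Pi$. For each edge $e$ from $c$ to $c'$ and all $p,p'\in\Pi$, add an edge $(e,p,p')$ from $(c,p)$ to $(c',p')$ with the type and displacement of $e$. For $p\neq p'$, add a \emph{short} edge from $(c,p)$ to $(c,p')$ with type $\sgn(p'-p)$ and displacement zero. Let $K$ be obtained from $G$ by attaching four discs along each admissible path of length at most $\ell$, where $\ell$ is large. Then (K1) holds, and total displacement defines $\Phi$ on $H_1(K;\Z)$.

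A triangle of three short edges is admissible. So is a triangle formed by one short edge and two edges over the same edge of $G_0$, traversed in opposite directions. These triangles generate the kernel of $H_1(G)\to H_1(G_0)$. Admissible paths of $G_0$ lift to admissible paths of $G$, with arbitrary $\Pi$-coordinates at their vertices. By Lemma~\ref{lem:graph}(3), $\Phi$ has finite kernel.

Suppose that the short edges at $(c,p)$ include the half-cube $\{s_l=-\eta\}$, and let $d$ be given by Lemma~\ref{lem:graph}(4). Take a lift of $d$ at $(c,p)$ and a short edge of type $-s(d)$. The short edge forms a corner of a triangle with every other edge at $(c,p)$. The lift of $d$ forms a corner of a triangle with each short edge and with each other lift of $d$. It forms a corner with the remaining edges by Lemma~\ref{lem:graph}(4). This proves (K3), and shows that the links are connected.

Next we choose weights. The vectors $b_p=\sum_{p'\neq p}\sgn(p'-p)$ sum to zero. By Lemma~\ref{lem:graph}(1), there are numbers $\mu_e(p)$ such that
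\[
\sum_{e\text{ starting at }c}\mu_e(p)s(e)=-b_p\quad\text{for all }c,p,
\qquad
\sum_{p}\mu_e(p)=0\quad\text{for all }e.
\]
For small $\varepsilon>0$, give $(e,p,p')$ the weight $w_e+\varepsilon(\mu_e(p)+\mu_{\bar e}(p'))$ and give each short edge the weight $\varepsilon|\Pi|$. These weights are positive and balanced at every vertex. The edges over $e$ have total weight $|\Pi|^2w_e$, so the equations in (K4) hold for some real $\kappa>0$. Those equations and the balance equations are homogeneous and linear in the weights and $\kappa$, with rational coefficients. They therefore have a solution in positive integers. This gives (K2) and (K4).

Finally, write a rational $\phi$ interior to $C_i$ as $\sum c_\psi\psi$, summed over all $\psi\in\Psi\cap C_i$, with positive rational coefficients. To an edge from $(c,p)$ to $(c',p')$ with displacement $a$, assign the number
\[
\sum c_\psi a(\psi)+\varepsilon(p'_i-p_i),
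\]
where we take $\Pi$ and $\varepsilon$ to be rational. This is a cocycle representing $\phi\circ\Phi$. By the definition of $\Delta_s$, it is positive on $O_i$ for small $\varepsilon>0$. This proves (K5).
\end{proof}

\section{Acyclic Networks}\label{sec:networks}

We now break the system at a vertex into four-valent pieces without creating a directed cycle in any of the $m$ orientations. We write systems as formal sums of symbols $[s]$.

\begin{definition}
A \emph{network} is a finite graph, possibly disconnected, with $m$ acyclic orientations, whose vertices are of two kinds. A \emph{terminal} has valence one; its type $s$ has $s_i=1$ exactly when it is a source in the $i$th orientation. A \emph{junction} has valence four, has two incoming edges in every orientation, and has a \emph{spare pair} of edges that is never the incoming pair. A system is \emph{realizable} if it is the system of terminal types of a network.
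\end{definition}

Sums of realizable systems are realizable, and a single edge realizes $[s]+[-s]$.

\begin{example}\label{ex:swap}
Let $a,b$ be types with $a_j=1$ and $b_j=-1$, and let $a',b'$ be obtained by exchanging their $j$th entries. One junction realizes $[a]+[b]+[-a']+[-b']$. Its spare pair consists of the edges at $b$ and $-b'$. We call $[a]+[b]-[a']-[b']$ a \emph{swap}. The negative of a swap is a swap.
\end{example}

\begin{lemma}\label{lem:swap}
In this notation, let $W_1$ and $W_2$ be realizable systems containing $r[a']$ and $r[b']$ respectively. Then $W_1+W_2+r([a]+[b]-[a']-[b'])$ is realizable.
\end{lemma}

\begin{proof}
Take disjoint networks for $W_1$ and $W_2$ and $r$ junctions as in Example~\ref{ex:swap}. Splice the terminals of type $-a'$ of the junctions to terminals of type $a'$ of the first network. Splice those of type $-b'$ to the second network in the same way. In each orientation, the spliced edges at the first network all enter it or all leave it, and likewise for the second. So no directed cycle uses a spliced edge.
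\end{proof}

\begin{proposition}\label{prop:networks}
Let $W_0$ be a full system. There is $d>0$ such that $dW_0$ is realizable. Moreover, for every balanced system $W$, the system $W+NW_0$ is realizable for all sufficiently large multiples $N$ of $d$.
\end{proposition}

\begin{proof}
Let $H=\{s_l=\eta\}$ be a half-cube contained in $W_0$. We use only swaps among members of $H$. Fix $s^0\in H$, and let $s^j$ differ from it only in the coordinate $j\neq l$. Modulo swaps, each $[s]$ with $s\in H$ equals $[s^0]+\sum([s^j]-[s^0])$, summed over the $j$ with $s_j\neq s^0_j$. The vectors $s^0,s^j$ are linearly independent. Hence every integer combination of members of $H$ with vector sum zero is a sum of swaps.

Write $W_0=\mu_0+\bar\nu$, where $\mu_0$ and $\nu$ are supported on $H$ and $\bar\nu$ is obtained by negating each type in $\nu$. Let $\mathcal P$ be the set of nonnegative rational combinations $\mu$ of members of $H$ such that some multiple of $\mu+\bar\nu$ is realizable. Then $\nu\in\mathcal P$. Applying Lemma~\ref{lem:swap} to two copies of one network shows that, if $\mu\in\mathcal P$, then
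\begin{equation}\label{eq:move}
\mu+\varepsilon([a]+[b]-[a']-[b'])\in\mathcal P
\end{equation}
for every rational $\varepsilon$ with $0\leq\varepsilon\leq\frac12\min(\mu(a'),\mu(b'))$.

The systems $\nu$ and $\mu_0$ have the same vector sum, and hence the same size. Since $\mu_0$ is positive on all of $H$, every coordinate $j\neq l$ takes both values on the support of $\nu$. So small moves \eqref{eq:move} can enlarge the support by changing any such coordinate of any type already in it. We reach some $\mu\in\mathcal P$ that is positive on all of $H$.

Now $\mu_0-\mu$ is a positive rational combination of swaps. Divide its coefficients by a large integer $L$, apply the corresponding moves, and repeat $L$ times. All intermediate points stay close to the segment from $\mu$ to $\mu_0$, on which all entries have a positive lower bound. So the moves are allowed, and $\mu_0\in\mathcal P$. This gives $d$.

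Given $W$, subtract $[s]+[-s]$ for each of its members $s\notin H$. What remains is a sum of, say, $q$ swaps. By Lemma~\ref{lem:swap}, adding $2dW_0$ to a swap gives a realizable system. Thus $W+2qdW_0$ is realizable, and we may add further copies of $dW_0$.
\end{proof}

\section{Filling In the Vertices}\label{sec:filling}

Fix a vertex $c$ of the complex $K$ of Proposition~\ref{prop:complex}, and write $F=F_c$. Let $R_i^\pm\subset F$ be the subsurfaces determined by $O_i$. They are connected by (K3), and $\chi(R_i^+)=\chi(R_i^-)$ by (K2).

\begin{proposition}\label{prop:filling}
There is $d>0$ such that, for all sufficiently large multiples $N$ of $d$, the surface $F$ bounds a compact connected oriented $3$-manifold $X$ with the following properties.
\begin{enumerate}
\item[(i)] For $i\in I$, $X$ is a product over $R_i^+$.
\item[(ii)] For $i\notin I$, $H_*(X,R_i^+;\Z)$ is $\Z/2$ in degree $1$ and zero otherwise.
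\item[(iii)] $H_1(X;\Q)$ is spanned by curves that lie in single patches.
\end{enumerate}
\end{proposition}

A network will give us a group presentation. The following lemma makes any presentation $3$-dimensional at the cost of adding handles.

\begin{lemma}\label{lem:handles}
Let $\Sigma$ be a compact connected oriented surface and let $D\subset\Sigma$ be a disc meeting $\partial\Sigma$ in an arc. Fix a basis of $\pi_1(\Sigma)$ given by loops based in $D$ that are disjoint simple arcs outside $D$. Fix finitely many words in this basis and in finitely many extra letters. Let $D_g\subset\Sigma_g$ be obtained from $D\subset\Sigma$ by adding $g$ handles inside $D$. For all large $g$, there is a compact connected oriented $3$-manifold $X$ such that the following hold.
\begin{enumerate}
\item $\partial X$ is the union of $\Sigma_g$ and a connected surface $\Sigma^-$ along their common boundary.
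\item Up to homotopy, $X$ is obtained from $\Sigma_g$ by attaching a $1$-cell for each extra letter and a $2$-cell for each word, after elements of $\pi_1(D_g)$ have been inserted between the letters of that word.
\item Every $1$-cycle in $\Sigma_g$ is homologous in $X$ to the sum of a cycle in $D_g$ and a cycle in $\Sigma^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each extra letter, attach a $1$-handle to the lower side of $\Sigma\times[0,1]$, next to $D$. Every letter is now represented on the lower boundary by an arc with its ends on $D$, and these arcs are disjoint. Draw each word as a closed curve, using parallel copies of the arcs joined by chords in $D$. All crossings lie in $D$.

Replace $D\times[0,1]$ by $D_g\times[0,1]$. Use one handle at each crossing to carry one strand over the other. Use one more handle for each curve, which that curve runs over once and the other curves avoid. The curves are now simple and disjoint. Each has a dual curve in $D_g$ that meets it once and misses the others. Attach $2$-handles along the curves to obtain $X$, and identify $\Sigma_g$ with the upper side.

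Part (2) is clear, and the dual curves show that $\Sigma^-$ is connected. For (3), push a cycle to the lower side and add multiples of the dual curves until it has algebraic intersection zero with every attaching curve. It is then homologous to a cycle that misses those curves.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:filling}]
Call the two patches given by (K3) the \emph{top} and the \emph{bottom}. Changing the $i$th sign of every type only exchanges $R_i^+$ and $R_i^-$, which does not affect the statement. So we may assume that the top has type $\one$ and the bottom has type $-\one$. Let $W_0$ be the full system in (K2), and let $d$ be given by Proposition~\ref{prop:networks}.

\medskip\noindent\textbf{Step 1: A basis.}
Let $\Sigma$ be the union of all patches except the bottom. For each patch $P$ of $\Sigma$, choose a seam $\beta_P$ that it shares with the bottom. If $P$ is not the top, also choose a seam $\alpha_P$ that it shares with the top. Mark a point on every seam.

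The patch $P$ deformation retracts to a graph consisting of a central vertex, $2\operatorname{genus}(P)$ loops at this vertex, the boundary circles other than $\beta_P$, and a spoke from the center to the marked point of each of these circles. The union of these graphs is a spine of $\Sigma$. The union over the patches in $R_i^+$ is a spine of $R_i^+$.

Form a maximal tree from both spokes at each $\alpha_P$ and one spoke at every other seam of the spine. It gives a basis of $\pi_1(\Sigma)$, whose members we name and assign types as follows.
\begin{itemize}
\item A \emph{handle loop} in a patch has the type of that patch.
\item A \emph{seam loop} $\delta$, between patches of types $s$ and $s'$, has type $\max(s,s')$, taken coordinatewise.
\item A \emph{crossing loop} $\tau_\delta$, given by a spoke at $\delta$ that is not in the tree, has type $\min(s,s')$.
\end{itemize}
Pushing the loops apart along the tree makes them disjoint outside a disc $D$ in the top that meets $\partial\Sigma$ in an arc.

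The group $\pi_1(R_i^+)$ is freely generated by the loops whose $i$th sign is positive, with one modification. If the tree spoke at such a seam loop $\delta$ lies outside $R_i^+$, then $\delta$ is replaced by its conjugate under $\tau_\delta^{\pm1}$. In particular, $\pi_1(R_i^+)$ is a free factor, with a complement freely generated by the loops whose $i$th sign is negative.

\medskip\noindent\textbf{Step 2: Two networks.}
The rank of $\pi_1(R_i^+)$ is $1-\chi(F)/2$ for every $i$, so the types of the basis sum to a multiple of $\one$. Start with some value $N=N_0$, and add \emph{dummy} members of type $\pm\one$ to obtain a balanced system. Each time $N$ increases by $1$, the new handle loops, together with new dummies standing for the bottom, add $2W_0$ to this system.

For every type $s$, one of $\pm s$ occurs in $W_0$. So $[s]$ can be completed to a balanced system by adding either $[-s]$ or $W_0-[s]$, using only types from $W_0$. After increasing $N$ to a large multiple of $d$, we can therefore split our system into two balanced parts. The first contains all the crossing loops, and otherwise only handle loops and dummies. The second contains all the seam loops.

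Now add a large multiple of $dW_0$ to both parts. By Proposition~\ref{prop:networks}, we reach a multiple $N_1$ of $d$ for which both parts are realized by networks. Each basis loop labels one terminal, and the remaining terminals are dummies.

\medskip\noindent\textbf{Step 3: Relators.}
Take an extra letter for each edge of the two networks, and take the following words.
\begin{itemize}
\item For a junction with edges $b_1,b_2,b_3,b_4$ and spare pair $\{b_1,b_2\}$, take $b_1b_2$ and $b_1b_3b_4$.
\item For a terminal with edge $b$ and label $y$, take $yb$.
\item For a dummy terminal with edge $b$, take $b$ if its type is $\one$, and nothing if its type is $-\one$.
\end{itemize}
We make one change to account for $I$. Let $t$ be the type with $t_i=1$ exactly when $i\in I$. If $t\neq\one$, choose a handle loop $y$ of type $t$ or $-t$. One exists because $W_0$ is full and the top has type $\one$. Replace its word $yb$ by $y^2b$ in the first case and by $yb^2$ in the second. Let $X$ be given by Lemma~\ref{lem:handles}, with $g=g_1$ to be chosen later. Regard $\Sigma^-$ as the bottom and $D_{g_1}$ as part of the top.

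Fix $i\in I$. We eliminate the generators that are not in $\pi_1(R_i^+)$. Go through the vertices of the first network, and then those of the second, in an order compatible with the $i$th orientation. At a source, the word solves for the edge letter. At a sink labelled $y$, it solves for $y$. At a junction whose incoming edges are $b_3,b_4$, we solve for $b_1$ and then for $b_2$. At any other junction exactly one of $b_1,b_2$ is incoming; we solve for the other, and then for the remaining edge. The seam loops at the sources of the second network are known when they are needed, since all crossing loops have been dealt with by then.

Each word is used once. It eliminates a generator that occurs in it exactly once, and all its other letters are already known. This includes the inserted elements of $\pi_1(D_{g_1})\subset\pi_1(R_i^+)$ and the squared letter. Hence $\pi_1(R_i^+)\to\pi_1(X)$ is an isomorphism, and (i) follows from Theorem~\ref{thm:stallings}.

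For $i\notin I$, the same order makes the relative boundary map a square triangular matrix. This time the squared letter is the one being solved for, so one diagonal entry is $2$ and the others are $1$. This proves (ii). In particular $H_1(\Sigma_{g_1};\Q)$ maps onto $H_1(X;\Q)$, and (iii) follows from Lemma~\ref{lem:handles}(3).

\medskip\noindent\textbf{Step 4: Correcting the genus.}
The top and bottom are now too large in proportion to the other patches. We enlarge the other patches by stacking copies of a fixed block on the top.

Let $\Sigma'$ be the boundary connected sum of a disc with surfaces $L_e$, one for each patch $P_e$ other than the top and bottom, where $L_e$ has genus $dw_e$ and one boundary circle. Give the handle loops of $L_e$ the type $s(e)$. Together with dummies they form the realizable system $2dW_0$. The construction of Step 3, without a squared letter, gives a manifold $J$ with $\partial J=\Sigma'_g\cup J^-$. Here $g$ is now fixed, and $J^-$ has one boundary circle and some genus $g'$. For every $i$, $J$ is a product over
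\begin{equation}\label{eq:block}
J^-\cup\bigcup_{s_i(e)=-1}L_e .
\end{equation}
Comparing the genera of the two sides and using (K2) gives $g-g'=d(w_{\rm top}-w_{\rm bot})$.

Suppose that the top of $X$ has genus at least $g'$. Glue $J$ to $X$ by identifying $J^-$ with a subsurface in the interior of the top. Choose disjoint bands in the rest of the top, joining the arc $L_e\cap J^-$ to the seam $\alpha_{P_e}$ for each $e$. Declare $L_e$ and its band to be part of $P_e$. The patches stay connected and are adjacent along seams as before. The genus of $P_e$ grows by $dw_e$, and that of the top changes by $g-g'$.

By \eqref{eq:block}, $X\cup J$ deformation retracts to $X$ with the surfaces $L_e$ for which $s_i(e)=-1$ attached along arcs. The new $R_i^-$ is the old one, extended by bands, with the same surfaces attached along the same arcs. So $H_*(X,R_i^-)$ is unchanged, and $\pi_1(R_i^-)\to\pi_1(X)$ remains an isomorphism for $i\in I$. Thus (i) and (ii) persist, by Theorem~\ref{thm:stallings} and duality.

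Property (iii) also persists. Indeed, $H_1(J)$ is spanned by handle loops of $\Sigma'_g$, which lie in new patches. The homology of the old top is spanned by $H_1(J^-)$, by its seams, and by curves in the new top. Every other old patch lies in a new patch.

Now let $N=N_1+jd$. Take $g_1=jdw_{\rm bot}$ in Step 3 and attach $j$ blocks. At every stage the top has genus at least $jd\min(w_{\rm top},w_{\rm bot})$, so all of this is possible when $j$ is large. In total, every patch $P_e$ other than the bottom has gained genus $jdw_e$, as required. The genus of the bottom is then also correct, because it is determined by $\chi(R_i^+)=\chi(X)=\chi(R_i^-)$. Hence $\partial X$ is $F$.
\end{proof}

\section{Ensuring $M$ Has the Right Homology}\label{sec:homology}

Choose $N$ so that Proposition~\ref{prop:filling} applies at every vertex, and glue the pieces $X_c$ as in Section~\ref{sec:warmup}. We are free to change the gluing along each page by a product of Dehn twists, since this does not affect Proposition~\ref{prop:one}. We call the resulting manifolds \emph{regluings}. By (K4) we may identify $H^1(K;\Z)$ with $\Z^n$.

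Regluing by $T_\gamma^j$ is Dehn surgery on $\gamma$, with distinct slopes for distinct $j$. Exactly one slope on the boundary of the exterior of $\gamma$ is rationally null-homologous there. Filling along it gives a first Betti number one larger than all other fillings do. This slope is the meridian exactly when $\gamma$ is nonzero in $H_1(M;\Q)$. So if $\gamma$ is nonzero, twisting lowers $b_1(M)$. If $\gamma$ is zero, twisting leaves $b_1(M)$ unchanged for all but at most one $j$.

\begin{proposition}\label{prop:faces}
Let $M$ be any regluing with the least first Betti number. Then $\sigma:\Z^n\to H^1(M;\Z)$ is an isomorphism, $x_M\circ\sigma=2N\kappa\,x$, and the fibered faces of $M$ are those corresponding to $\mathcal M$.
\end{proposition}

\begin{proof}
By minimality, every simple closed curve in a page is zero in $H_1(M;\Q)$. By Proposition~\ref{prop:filling}(iii), every class in $H^1(M;\Z)$ then restricts to zero on each $X_c$. Consider the exact sequence
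\[
H_2(Y)\to H_2(M)\to H_2(M,Y)\cong\bigoplus_cH^1(X_c).
\]
The second map is Poincar\'e duality followed by restriction, so it vanishes. Hence $\sigma$ is onto.

Let $\phi$ be rational and interior to $C_i$. By (K5), after replacing $\phi$ by a multiple, it is represented by an integer cocycle $u$ that is positive on $O_i$. Propositions~\ref{prop:one} and~\ref{prop:filling} show that $\sigma(\phi)$ is fibered exactly when $i\in I$. With (K4), they also give
\[
x_M(\sigma(\phi))=2N\sum_{e\in O_i}w_eu(e)=2N\kappa\,\phi(v_i)=2N\kappa\,x(\phi).
\]
By symmetry and continuity, this holds on all of $\R^n$. In particular $\sigma$ is injective.
\end{proof}

\section{Ensuring $M$ is Hyperbolic}\label{sec:hyperbolic}

It remains to show that we can choose the regluing to be hyperbolic. We need one more consequence of Proposition~\ref{prop:filling}(iii).

\begin{lemma}\label{lem:seams}
Distinct seams $\delta,\delta'$ of $F_c$ are not homotopic in $X_c$, with either orientation.
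\end{lemma}

\begin{proof}
Suppose that $\delta\pm\delta'$ lies in the kernel $L$ of $H_1(F_c;\Q)\to H_1(X_c;\Q)$. It has zero intersection with $L$, which is isotropic, and with all curves in patches. These together span $H_1(F_c;\Q)$ by Proposition~\ref{prop:filling}(iii). On the other hand, (K1) gives a third seam between the two patches that meet along $\delta$. So some closed curve meets $\delta$ once and misses $\delta'$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:hyperbolic}
If $I$ is nonempty, some regluing with the least first Betti number is hyperbolic.
\end{proposition}

\begin{proof}
Fix $i\in I$ and an integer cocycle $u$ that is positive on $O_i$. Since $n\geq2$, we can add a fixed cocycle to a large multiple of $u$ to make its class primitive. The fiber $S=S_u$ is then connected. Let $f$ be the monodromy described in Remark~\ref{rem:monodromy}. Regluing along a curve $\gamma$ replaces $f$ by $T_\gamma^jf$, where $\gamma$ is placed in the first copy of its page.

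Let $\zeta(f)$ be the largest number of disjoint, pairwise non-isotopic, essential non-peripheral curves in the pseudo-Anosov pieces of $f$. Among the regluings with the least first Betti number, choose one that maximizes $\zeta(f)$. Let $\gamma$ be an essential non-peripheral curve in the first copy of a page.

First suppose that two curves in the orbit of $\gamma$ cross. The orbit then fills an invariant subsurface $Z$ with no annular components, and $f$ permutes these components cyclically. Every pseudo-Anosov piece of $f$ lies in $Z$ or is disjoint from it. By Lemma~\ref{lem:LM}, applied to the first return map, $T_\gamma^jf$ is pseudo-Anosov on $Z$ for large $j$. It agrees with $f$ outside $Z$ and gives the same first Betti number. By maximality, the components of $Z$ were already pseudo-Anosov pieces of $f$. Thus $\gamma$ is a non-peripheral curve of such a piece, and so it crosses no periodic curve.

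Otherwise the orbit of $\gamma$ is a multicurve, and $\gamma$ is periodic. We show that this cannot happen. Choose $\gamma'$ in the same page crossing $\gamma$. By the previous paragraph, $\gamma'$ is periodic too. For large $j$, the map $f'=T_\gamma^jf$ has the same pseudo-Anosov pieces as $f$, so it also maximizes $\zeta$. Since $\gamma$ is periodic under $f'$, so is $\gamma'$. But for a common period $l$, the maps $(f')^l$ and $f^l$ differ by a positive multitwist about the orbit of $\gamma$, which does not fix $\gamma'$. This is a contradiction.

The other copies of the pages are iterates of the first copies, and together they cover $S$ up to annuli. So every periodic curve of $f$ is isotopic to the core of one of the annuli at the bindings. Suppose that there is such a curve, and iterate until it is the last core at its binding. It is then a seam in the interior of some $R_c^-$. Its image is a periodic non-peripheral curve in $R_c^+$, and hence is a seam in the interior of $R_c^+$. These two seams are homotopic in $X_c$, contradicting Lemma~\ref{lem:seams}. So $f$ has no periodic curves. It is therefore pseudo-Anosov, and $M$ is hyperbolic.
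\end{proof}

Propositions~\ref{prop:faces} and~\ref{prop:hyperbolic} prove the Main Theorem, with $k=2N\kappa$.

\section{Discussion and Further Questions}\label{sec:discussion}

The Main Theorem does not hold for cusped manifolds. A fibered class is nonzero on every boundary torus, so the open fibered cones of a cusped manifold miss a subspace of codimension two. Consider the $n$-cube with all faces marked. Its section by such a subspace has at least $n-2$ pairs of facets. If the subspace misses the open faces of the cube, each of these pairs lies in at least two pairs of facets of the cube, and no pair is used twice. This forces $2(n-2)\leq n$. So for $n\geq5$, this marked polytope occurs for no cusped manifold.

\begin{question}
Which marked polytopes arise, up to scale, from cusped hyperbolic $3$-manifolds? Is the existence of a rational subspace of codimension two missing the marked faces the only condition?
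\end{question}

Our construction gives no useful control over the factor $k$, since both the graph and the networks are very large.

\begin{question}
How does the least possible $k$ depend on the marking? Is it largest when every face is marked?
\end{question}

Finally, each fibered face carries an entropy function, and the regluings of Section~\ref{sec:homology} change these functions on all faces together. In view of the realization theorem of \cite{HLW}, it is natural to ask how independent they are.

\begin{question}
Given one primitive class in each of several marked cones, no two of them opposite, which tuples of stretch factors can their monodromies have?
\end{question}

\end{document}
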